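# The critical fluid with Gaussian free energy: asymptotics of mobility and viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Model H of Hohenberg and Halperin, the stochastic Cahn–Hilliard–Navier–Stokes system for a fluid near its critical point, with Gaussian free energy and an ultra-violet cut-off. In four dimensions, and for every value of the coupling, we show that the mobility and the shear viscosity at length scale $L$ are of order $(\ln L)^{18/19}$ and $(\ln L)^{1/19}$, and that the relaxation time is of order $L^4(\ln L)^{-18/19}$. These are the exponents predicted by the renormalization-group calculation of Siggia, Halperin and Hohenberg (1976). For fractional free energies slightly below the critical dimension, we also establish the $\epsilon$-expansion of the dynamic exponents to first order. The proof builds competitors for two dual variational principles, one Fourier shell at a time.

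## 1. Setting and statement of main results

This paper concerns the slow relaxation of a fluid close to its critical point. In the standard description, known as Model H [HH77], a conserved order parameter $\varphi$ is transported by an incompressible velocity field $u$, on which it exerts a capillary force. Both fields are subject to thermal noise.

We work on the torus $(\mathbb R/L\mathbb Z)^d$ with $d\ge3$, $L\ge4\pi$ and volume $V=L^d$. Wave vectors always belong to $\Gamma:=\frac{2\pi}L\mathbb Z^d\setminus\{0\}$. We write $\varphi(x)=V^{-1/2}\sum_k\varphi_ke^{\iota k\cdot x}$, and likewise for $u$. Let $\Pi_r$ be the projection onto the modes $0<|k|\le r$, and let $P$ be the Leray projection, with symbol $P_q=\mathrm{Id}-|q|^{-2}q\otimes q$. The equations for $\varphi=\Pi_1\varphi$ and $u=\Pi_2Pu$ are

$$
\begin{aligned}
\partial_t\varphi+\Pi_1(u\cdot\nabla\varphi)&=\lambda_0\Delta\mu+\sqrt{2\lambda_0}\,\Pi_1\nabla\cdot\xi,\\
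\partial_tu+\Pi_2P(u\cdot\nabla u)&=\eta_0\Delta u+\Pi_2P(\mu\nabla\varphi)+\sqrt{2\eta_0}\,\Pi_2P\nabla\cdot\Xi .
\end{aligned}\tag{1}
$$

Here $\xi$ and $\Xi$ are independent space-time white noises, vector- and matrix-valued respectively. The constants $\lambda_0,\eta_0>0$ are the bare mobility and viscosity. The cut-off for $u$ is chosen so that it resolves the force $\mu\nabla\varphi$. The chemical potential $\mu$ is given by

$$
\mu_k=\chi_k^{-1}\varphi_k,\qquad \chi_k:=(m^\sigma+|k|^\sigma)^{-1}.
$$

The parameter $m\in[0,1]$ is the inverse correlation length, so that $m=0$ is the critical point. Short-range forces correspond to $\sigma=2$, and long-range forces to $\sigma<2$. The Gaussian measure proportional to $e^{-H}$, where $H=\frac12\int(\varphi\mu+|u|^2)$, is invariant, and $\mathbb E$ refers to this equilibrium.

Without the nonlinear terms, the mode $\varphi_k$ relaxes at rate $\lambda_0\gamma_k$, where $\gamma_k:=|k|^2/\chi_k$. At $m=0$, a fluctuation of size $\ell$ therefore has diffusivity $\lambda_0\ell^{-\sigma}$. The flow adds a Stokes–Einstein diffusivity of order $\ell^{2-d}/\eta_0$. The ratio of the second to the first is $\ell^\epsilon/(\lambda_0\eta_0)$, with

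$$
\epsilon:=\sigma+2-d .
$$

Thus $(\lambda_0\eta_0)^{-1}$ is the coupling constant, and for $\sigma=2$ the critical dimension is four.

Let $\mathcal G$ be the generator of (1). The relaxation time $t_{\rm rel}$ is the infimum of all $t$ for which $e^{t\mathcal G}$ has norm at most $e^{-1}$ on centered square-integrable functions.

**Theorem 1.1.** *Let $d=4$, $\sigma=2$ and $m=0$. For all $\lambda_0,\eta_0>0$ there is a constant $C$ such that for all $L\ge4\pi$*

$$
C^{-1}\le\frac{t_{\rm rel}}{L^4(\ln L)^{-18/19}}\le C .
$$

The logarithm comes from the divergence of the transport coefficients. For $|k|\le1$ and a unit vector $e\perp k$, we define the effective mobility $\lambda(k)$ and the effective viscosity $\eta(k)$ by

$$
\int_0^\infty\!\mathbb E\,\overline{\varphi_k(0)}\,\varphi_k(t)\,dt=\frac{\chi_k}{\lambda(k)\gamma_k},\qquad
\int_0^\infty\!\mathbb E\,\overline{e\cdot u_k(0)}\;e\cdot u_k(t)\,dt=\frac1{\eta(k)|k|^2}.\tag{2}
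$$

The integrals converge (Appendix A) and are real by reflection symmetry. Our bounds hold for every $e$, which we omit from the notation. For the linearized equations, (2) returns $\lambda_0$ and $\eta_0$. We set

$$
\alpha_*:=\frac{|S^{d-1}|}{(2\pi)^d}\frac{d-1}d,\qquad
\beta_*:=\frac{|S^{d-1}|}{(2\pi)^d}\frac{\sigma^2}{4d(d+2)},\qquad
\theta:=\frac{\alpha_*}{\alpha_*+\beta_*},
$$

$$
\tau(\Lambda):=1+\frac{\alpha_*+\beta_*}{\lambda_0\eta_0}\int_\Lambda^1\rho^{-1-\epsilon}\,d\rho .
$$

**Theorem 1.2.** *For every $d\ge3$ there are $\epsilon_0>0$ and $C_0<\infty$ with the following property. For all $\lambda_0,\eta_0>0$ there is a constant $C$ such that, whenever $0\le\epsilon\le\epsilon_0$, $L\ge4\pi$, $m\in[0,1]$ and $|k|\le1$, we have with $\Lambda:=\max\{|k|,m\}$*

$$
C^{-1}\Lambda^{C_0\epsilon^2}\le\frac{\lambda(k)}{\lambda_0\,\tau(\Lambda)^{\theta}}\le C\Lambda^{-C_0\epsilon^2},\qquad
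C^{-1}\Lambda^{C_0\epsilon^2}\le\frac{\eta(k)}{\eta_0\,\tau(\Lambda)^{1-\theta}}\le C\Lambda^{-C_0\epsilon^2}.
$$

*If $\epsilon$ and $\delta:=(\lambda_0\eta_0)^{-1}+\lambda_0/\eta_0$ are small, one may take $C=1+O(\epsilon+\delta)$.*

For $d=4$ and $\sigma=2$ we have $\epsilon=0$ and $\theta=\frac{18}{19}$. Up to constant factors, and uniformly in the volume, the theorem then gives

$$
\lambda(k)\asymp\lambda_0\Big(1+\frac{19\ln(1/\Lambda)}{192\pi^2\lambda_0\eta_0}\Big)^{18/19},\qquad
\eta(k)\asymp\eta_0\Big(1+\frac{19\ln(1/\Lambda)}{192\pi^2\lambda_0\eta_0}\Big)^{1/19}.
$$

For the three-dimensional long-range fluid with $\sigma=1$, the exponents of the logarithm are $\frac{40}{41}$ and $\frac1{41}$. For $d=3$ and $\sigma=1+\epsilon$ with small $\epsilon>0$, the divergence as $\Lambda\to0$ is algebraic:

$$
\lambda(k)=\Lambda^{-\frac{40}{41}\epsilon+O(\epsilon^2)},\qquad\eta(k)=\Lambda^{-\frac1{41}\epsilon+O(\epsilon^2)}.
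$$

In this case Section 8 also gives $t_{\rm rel}=L^{3+\epsilon/41+O(\epsilon^2)}$ at $m=0$.

The results have two limitations. First, the free energy in [HH77] contains a quartic term, which we omit. That term does not enter the formal one-loop flow of $(\lambda,\eta)$, and it is formally irrelevant in the examples above (marginally so for $d=4$), but we prove nothing about it. Second, we bound the ratios in the theorems and do not show that they converge.

Section 2 reviews earlier work. Section 3 explains the exponents by a system of ODEs, whose solution $(\tilde\lambda,\tilde\eta)$ is used throughout the proof. Section 4 bounds $\lambda(k)$ and $\eta(k)$ in terms of test functions and flows. Section 5 estimates the effect of one Fourier shell. The main step is Section 6, where the test functions and flows are constructed. Theorems 1.2 and 1.1 are proved in Sections 7 and 8.

## 2. Related work

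The divergence of transport coefficients in critical fluids was first explained by mode-coupling theory [KS68, K70]. Siggia, Halperin and Hohenberg [SHH76] treated Model H by the dynamic renormalization group in dimension $4-\epsilon$, and found the exponents $\frac{18}{19}\epsilon$ and $\frac1{19}\epsilon$ at first order. At $\epsilon=0$ their recursion relations predict the logarithms displayed above. We refer to [FM06] for the field-theoretic literature, and to [COSS24, RYSS24] for recent simulations and functional renormalization-group computations. We are not aware of an earlier rigorous derivation of these exponents, with or without the quartic term.

Rigorous results exist for several critical models with one running coefficient. The resolvent method of [LQSY04] led to the $(\ln t)^{2/3}$ law for two-dimensional asymmetric exclusion [Y04], and to the $\sqrt{\ln t}$ law for a tracer in the curl of the Gaussian free field [CHT22], both up to lower-order factors. Sharp asymptotics and Gaussian scaling limits are now known for the two-dimensional Burgers equation and related driven systems [CMT25, CKM26]. For the tracer, [CMOW25] determined the exact order of the mean-squared displacement, and [ABK24] proved a quenched invariance principle. Power-law superdiffusion of a tracer in a self-similar flow with small Hurst exponent was obtained in [ABK26].

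In those models a scaling or self-consistency relation fixes the exponent. In Model H such a relation fixes only the product $\lambda\eta$. The division of its growth between the two factors depends on the ratio $\alpha_*/\beta_*$ of two different integrals. An estimate that loses a constant factor in either integral therefore gives the wrong exponent.

We use the following known techniques. The iteration of two-scale expansions over independent Fourier shells, with a running proxy for the effective coefficient, is due to Chatzigeorgiou, Morfe, Otto and Wang [CMOW25]. Dual variational bounds for non-reversible generators appear in [FP94, LQSY04]. The commutation argument in Lemma 4.1 is standard in Fock-space estimates. To pass from resolvent bounds to the semigroup we use a theorem of Wei [W21].

In [CMOW25], a residual is carried through all shells and estimated at the end. Our iteration carries no residual. It runs from large to small length scales, and each step produces an exact competitor whose loss is measured in the renormalized energy. This is what allows us to treat two coefficients with different growth rates, as well as algebraic growth.

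## 3. Heuristics: ODEs for $(\lambda,\eta)$ as functions of the scale

We recall the one-loop argument of [SHH76], taking $m=0$. Suppose that all modes above $\Lambda$ have been absorbed into coefficients $(\lambda,\eta)$, and let $\varphi'$ be the part of $\varphi$ in a thin shell at $|l|\approx\Lambda$.

A slowly varying gradient $\nabla\mu$ exerts the force $-\varphi'\nabla\mu$, which drives the Stokes flow $u'=-(-\eta\Delta)^{-1}P(\varphi'\nabla\mu)$. The mean current $\mathbb Eu'\varphi'$ is proportional to $-\nabla\mu$. It raises the mobility by

$$
\frac1\eta\,\frac{d-1}d\int_{\rm shell}\frac{dl}{(2\pi)^d}\,|l|^{-\sigma-2}.
$$

A slow shear flow of unit rate changes the spectrum of $\varphi'$ by $l_1\partial_2\chi_l/(2\lambda\gamma_l)$. The resulting capillary stress raises the viscosity by

$$
\frac1\lambda\,\frac{\sigma^2}4\int_{\rm shell}\frac{dl}{(2\pi)^d}\,\frac{l_1^2l_2^2}{|l|^4}\,|l|^{-\sigma-2}.
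$$

This leads to the system

$$
-\Lambda\frac{d\tilde\lambda}{d\Lambda}=\frac{\alpha_*\Lambda^{-\epsilon}}{\tilde\eta},\qquad
-\Lambda\frac{d\tilde\eta}{d\Lambda}=\frac{\beta_*\Lambda^{-\epsilon}}{\tilde\lambda}.\tag{3}
$$

The proof uses only the solution of (3), not its derivation. We prescribe $(\tilde\lambda,\tilde\eta)(1)=\kappa(\lambda_0,\eta_0)$, where $\kappa\ge1$ is minimal subject to

$$
r:=\kappa^2\lambda_0\eta_0\ge r_0
$$

for a large constant $r_0=r_0(d)\ge1$. Then

$$
(\tilde\lambda\tilde\eta)(\Lambda)=r+(\alpha_*+\beta_*)\int_\Lambda^1\rho^{-1-\epsilon}d\rho,\qquad
\tilde\lambda=\kappa\lambda_0\Big(\frac{\tilde\lambda\tilde\eta}r\Big)^{\theta},\qquad
\tilde\eta=\kappa\eta_0\Big(\frac{\tilde\lambda\tilde\eta}r\Big)^{1-\theta}.\tag{4}
$$

From now on $0\le\epsilon\le\epsilon_0\le\frac14$, so that $\sigma\ge1$. Except in Section 8, the constants in $\lesssim$ and $O(\cdot)$ depend only on $d$.

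The running coupling constant satisfies

$$
\frac{\Lambda^{-\epsilon}}{(\tilde\lambda\tilde\eta)(\Lambda)}\lesssim\epsilon+\frac1{r+\ln(1/\Lambda)}.\tag{5}
$$

Indeed, if $\epsilon\ln(1/\Lambda)\le1$, then $\Lambda^\epsilon\tilde\lambda\tilde\eta\gtrsim r+\ln(1/\Lambda)$. Otherwise $\Lambda^\epsilon\tilde\lambda\tilde\eta\gtrsim(1-\Lambda^\epsilon)/\epsilon\gtrsim1/\epsilon$. We choose $\epsilon_0$ and $1/r_0$ so small that the left-hand side of (5) is at most $\frac12\min\{1,1/\alpha_*\}$.

## 4. Variational bounds based on test functions and flows

We write $\langle F,G\rangle=\mathbb E\bar FG$, and we set

$$
Z_k:=\chi_k^{-1/2}\varphi_k,\qquad a_k:=\frac\partial{\partial Z_k},\qquad c_q:=\iota\frac\partial{\partial u_q}\qquad(|k|\le1,\ |q|\le2).
$$

As usual, the modes $k$ and $-k$ are treated as independent variables. The operator $c_q$ is vector-valued and transverse to $q$. Gaussian integration by parts gives

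$$
Z_k=a_k^*+a_{-k},\qquad u_q=\iota(c_q^*-c_{-q}),\qquad[a_k,a_l^*]=\delta_{kl},\qquad[c_q,c_p^*]=\delta_{qp}P_q .
$$

We say that the Hermite polynomial $a_{k_1}^*\cdots a_{k_n}^*1$ has particles $k_1,\dots,k_n$. It is an eigenfunction of

$$
\mathcal N:=\sum_k\gamma_ka_k^*a_k\qquad\text{and}\qquad\mathcal P:=\sum_k|k|\,a_k^*a_k .
$$

The phrase "$\mathcal P\le R$ on $G$" means that $G$ is a combination of such polynomials with $\sum_i|k_i|\le R$. The space of polynomials in $(Z_k)_{|k|\le\Lambda}$ is denoted by $\mathcal H_\Lambda$.

A *family* is a finitely supported collection $h=(h_k)_{k\in\Gamma}$ of polynomials in $\varphi$, with norm $\|h\|^2=\sum_k\|h_k\|^2$. A family is either scalar or *transverse*, meaning vector-valued with $k\cdot h_k=0$. To a polynomial $F$ we associate a scalar family $DF$ and a transverse family $XF=(X_qF)_q$ by

$$
(DF)_k:=\gamma_k^{1/2}a_kF,\qquad
X_q:=V^{-1/2}\sum_{k+l=q}s(k,l)Z_{-l}\,a_k,\qquad
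s(k,l):=\Big(\frac{\chi_l}{\chi_k}\Big)^{1/2}\frac{P_qk}{|q|}.
$$

In kernels, $q$ always stands for $k+l$, and terms with $k+l=0$ are omitted. Note that $D^*D=\mathcal N$. Since $P_qk=-P_ql$, we may split $X=S+B$ into scattering and pair annihilation:

$$
S_q=V^{-1/2}\sum_{k+l=q}s(k,l)\,a_{-l}^*a_k,\qquad B_q=V^{-1/2}\sum_{k+l=q}b(k,l)\,a_la_k,
$$

$$
b(k,l):=\frac{s(k,l)+s(l,k)}2=\frac{(\chi_k\chi_l)^{1/2}}2\big(|k|^\sigma-|l|^\sigma\big)\frac{P_qk}{|q|}.
$$

A superscript $\Lambda$ on $X$, $S$ or $B$ restricts the sums to $|k|,|l|\le\Lambda$. Thus $X=X^1$.

The generator is $\mathcal G=-\mathcal S+\mathcal A$, where

$$
\mathcal S=\lambda_0\mathcal N+\eta_0\sum_q|q|^2c_q^*\cdot c_q,\qquad
\mathcal A=\sum_q|q|\big(c_q^*\cdot X_q-c_q\cdot X_q^*\big)+\mathcal A_E,\tag{6}
$$

and $\mathcal A_E$ is the derivative along the vector field $-\Pi_2P(u\cdot\nabla u)$. To verify (6), note that the transport of $\varphi$ contributes $-\iota\sum_q|q|\,u_q\cdot X_q$. The capillary force contributes $-\sum_q|q|N_q\cdot c_q$, where

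$$
N_q=V^{-1/2}\sum_{k+l=q}s(k,l)Z_kZ_l=X_q^*-X_{-q}.
$$

Since $0\notin\Gamma$, a ball of any radius $\rho$ around the origin contains $O(V\rho^d)$ points of $\Gamma$. Hence

$$
V^{-1}\sum_{|l|\le\rho}|l|^{-n}\lesssim\rho^{d-n}\qquad\text{for }n\le d-1.\tag{7}
$$

**Lemma 4.1.** *For $\Lambda\le1$ and $G\in\mathcal H_\Lambda$ we have $\|X^\Lambda G\|\lesssim\Lambda^{d/2-1}\|\mathcal PG\|$. If $h$ is a transverse family with components in $\mathcal H_\Lambda$ on which $\mathcal P\lesssim\Lambda$, then $\|(X^\Lambda)^*h\|\lesssim\Lambda^{d/2}\|h\|$.*

*Proof.* We first show that, with all sums restricted to $|k|,|l|\le\Lambda$,

$$
V^{-1}\sum_l\Big(1+\frac{|k|}{|l|}\Big)|s(k,l)|^2\lesssim\Lambda^{d-2}|k|^2,\qquad
V^{-1}\sum_{k+l=q}\frac{|b(k,l)|^2}{|k||l|}\lesssim\Lambda^{d-2}.\tag{8}
$$

We have $|P_qk|\le\min\{|k|,|l|\}$ and $\chi_l/\chi_k\le\max\{1,(|k|/|l|)^\sigma\}$. The summand of the first sum is thus $O((|k|/|l|)^{\sigma-1})$ if $|l|\le|k|/2$, and $O(|k|^2/|q|^2)$ otherwise. In the second sum we may assume $|l|\le|k|$. Then $|k|^\sigma-|l|^\sigma\le\sigma|k|^{\sigma-1}|q|$, which gives

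$$
|b(k,l)|\lesssim(|k|/|l|)^{\sigma/2-1}.\tag{9}
$$

The summand is therefore $O(|l|^{-2}+\Lambda^{\sigma-3}|l|^{1-\sigma})$. Both bounds in (8) now follow from (7).

For any polynomials $G_l$, the commutation relations and Young's inequality with weights $|p|/|l|$ give

$$
\Big\|\sum_la_l^*G_l\Big\|^2=\sum_l\|G_l\|^2+\sum_{l,p}\langle a_pG_l,a_lG_p\rangle\le\sum_l\Big\langle G_l,\Big(1+\frac{\mathcal P}{|l|}\Big)G_l\Big\rangle .
$$

We apply this to $S_q^\Lambda G$ and sum over $q$. By (8) and the identity $(|k|+\mathcal P)a_k=a_k\mathcal P$,

$$
\|S^\Lambda G\|^2\lesssim\Lambda^{d-2}\sum_k|k|\big\langle a_kG,(|k|+\mathcal P)a_kG\big\rangle=\Lambda^{d-2}\|\mathcal PG\|^2 .
$$

By Cauchy–Schwarz and (8),

$$
\|B^\Lambda G\|^2\lesssim\Lambda^{d-2}\sum_{k,l}|k||l|\,\|a_la_kG\|^2\le\Lambda^{d-2}\|\mathcal PG\|^2 .
$$

For the last claim, put $G=(X^\Lambda)^*h$. Then $\mathcal P\lesssim\Lambda$ on $G$, and so $\|G\|^2=\langle X^\Lambda G,h\rangle\lesssim\Lambda^{d/2}\|G\|\|h\|$. $\square$

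We now define the two kinds of competitors. Let $m\le\Lambda\le1$. A family $h$ is *$\Lambda$-admissible* if, for every $k$, we have $h_k\in\mathcal H_\Lambda$ and $|k|+\mathcal P\le12\Lambda$ on $h_k$.

A *test pair at level $\Lambda$* consists of a polynomial $F\in\mathcal H_\Lambda$ with $\mathcal P\le8\Lambda$ on $F$, and a deterministic transverse family $y$ supported in $|q|\le\Lambda$. The families $DF$ and $Y:=y+X^\Lambda F$ are then $\Lambda$-admissible. The energy of the pair is

$$
E:=\tilde\lambda(\Lambda)\|DF\|^2+\tilde\eta(\Lambda)^{-1}\|Y\|^2.\tag{10}
$$

A *flow at level $\Lambda$* consists of a scalar family $j$ supported in $|k|\le\Lambda$ and a transverse family $v$ supported in $|q|\le2\Lambda$. We require that both be $\Lambda$-admissible and that $\mathcal P\le28|q|$ on $v_q$. The divergence and the energy of the flow are

$$
\operatorname{div}(j,v):=D^*j+(X^\Lambda)^*v,\qquad E:=\tilde\lambda(\Lambda)^{-1}\|j\|^2+\tilde\eta(\Lambda)\|v\|^2.\tag{11}
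$$

One may think of $j$ as a diffusive current, of $v$ as a velocity gradient, and of (11) as the total dissipation. The next lemma connects competitors at level $1$ with the dynamics (1). We write $\|U\|_1^2:=\langle U,\mathcal SU\rangle$, and $\|\cdot\|_{-1}$ for the dual norm.

**Lemma 4.2.** *Let $U$ be in the domain of $\mathcal G$. For transverse families $h$ supported in $|q|\le2$, set*

$$
Jh:=\sum_q|q|^{-1}c_q^*\cdot h_q,\qquad Kh:=\sum_q|q|\,c_q^*\cdot h_q .
$$

*A test pair at level $1$ with energy $E$ satisfies*

$$
\big|\langle Ky,U\rangle-\langle F,\mathcal GU\rangle\big|^2\le\kappa E\,\|U\|_1^2.\tag{12}
$$

*A flow at level $1$ with energy $E$ satisfies*

$$
\big|\langle\operatorname{div}(j,v),U\rangle-\langle Jv,\mathcal GU\rangle\big|^2\le\big(1+O(\delta+\delta^2)\big)\kappa E\,\|U\|_1^2.\tag{13}
$$

*Proof.* By Lemma A.1, the adjoint of $-\mathcal G$ acts on polynomials as $\mathcal S+\mathcal A$. The operator $\mathcal S$ preserves the order of the Wiener chaos in $u$, so terms of different order are orthogonal for $\|\cdot\|_{-1}$.

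By (6) we have $\mathcal AF=KXF$. The expression in (12) is thus $\langle\mathcal SF+KY,U\rangle$, and

$$
\|\mathcal SF+KY\|_{-1}^2\le\lambda_0\|DF\|^2+\eta_0^{-1}\|Y\|^2\le\kappa E .
$$

Again by (6), we have $\mathcal AJv=-X^*v+Q$, where $Q=\sum_{p,q}(c_p^*\otimes c_q^*):Q_{pq}$ is of second order in $u$. The coefficients $Q_{pq}$ are functions of $\varphi$. Since

$$
\mathcal A_Eu_n=-\iota V^{-1/2}\sum_{p+q=n}(u_p\cdot n)P_nu_q,
$$

they obey

$$
\|Q_{pq}\|\le\frac{|p|}{|q|}\|X_pv_q\|+V^{-1/2}\|v_{p+q}\| .
$$

The expression in (13) equals $\langle D^*j+\mathcal SJv+Q,U\rangle$. Because $\mathcal P\le28|q|$ on $v_q$, Lemma 4.1 and $\gamma_k\le2|k|^2$ give $\|Xv_q\|+\|Dv_q\|\lesssim|q|\,\|v_q\|$. Using (7) with $n=2$ in the last line, we find

$$
\begin{aligned}
\|D^*j\|_{-1}^2&\le\lambda_0^{-1}\|j\|^2,\\
\|\mathcal SJv\|_{-1}^2&=\eta_0\|v\|^2+\lambda_0\sum_q|q|^{-2}\|Dv_q\|^2\le\big(\eta_0+O(\lambda_0)\big)\|v\|^2,\\
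\|Q\|_{-1}^2&\le\sum_{p,q}\frac{2\|Q_{pq}\|^2}{\eta_0(|p|^2+|q|^2)}\lesssim\eta_0^{-1}\|v\|^2 .
\end{aligned}
$$

This yields (13), since $\lambda_0^{-1}\|j\|^2+\eta_0\|v\|^2\le\kappa E$, $\lambda_0/\eta_0\le\delta$ and $\eta_0^{-2}\le\delta^2$. $\square$

## 5. Estimate of the coupling to one Fourier shell

Fix $\Lambda$ with $m\le\Lambda\le\frac12$. We call a wave vector *old* if $|k|\le\Lambda$, and *new* if $\Lambda<|k|\le2\Lambda$. The operators $D^\circ,\mathcal P^\circ$ are the parts of $D,\mathcal P$ with old indices, and $D',\mathcal N'$ are the parts of $D,\mathcal N$ with new indices.

The consecutive scales $\Lambda$ and $2\Lambda$ are not separated. To measure how much of a family lives close to the cut-off, we use

$$
[h]^2:=\frac1\Lambda\sum_k\big\langle h_k,(m+|k|+\mathcal P)h_k\big\rangle .
$$

For $\Lambda$-admissible families we have $[h]\lesssim\|h\|$.

Sorting the terms of $X^{2\Lambda}$ by the type of their indices gives

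$$
X^{2\Lambda}=X^\Lambda+TD^\circ+M+S'+B'.\tag{14}
$$

Here $S'$ and $B'$ collect the terms of $S$ and $B$ with both indices new. The operator $TD^\circ$ is the part of $S$ with $k$ old and $l$ new, that is,

$$
(Tj)_q:=V^{-1/2}\sum_{\substack{k+l=q\\k\text{ old},\ l\text{ new}}}\gamma_k^{-1/2}s(k,l)\,a_{-l}^*j_k .
$$

Finally $M=M_S+M_B$, where $M_S$ is the part of $S$ with $k$ new and $l$ old, and $M_B$ is the part of $B$ with exactly one new index. The five operators in (14) change the number of new particles by $0,+1,-1,0,-2$, respectively.

The operator $T$ describes the Stokes flow of Section 3. The response of the shell to a shear is described by

$$
Rh:=V^{-1/2}\sum_{k,l\text{ new}}\frac{a_k^*a_l^*\;b(k,l)\cdot h_{k+l}}{\gamma_k+\gamma_l}.
$$

On families with components in $\mathcal H_\Lambda$, the commutation relations give

$$
T^*T=\alpha,\qquad\mathcal N'R=B'^*,\qquad B'R=\beta,\qquad\|D'Rh\|^2=\langle h,\beta h\rangle,\tag{15}
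$$

where $\alpha$ and $\beta$ act on the components by multiplication with

$$
\alpha_k:=V^{-1}\sum_{l\text{ new}}\frac{\chi_l\,|P_{k+l}k|^2}{|k|^2|k+l|^2},\qquad
\beta_q:=2V^{-1}\sum_{\substack{k+l=q\\k,l\text{ new}}}\frac{b(k,l)\otimes b(k,l)}{\gamma_k+\gamma_l}.
$$

**Lemma 5.1.** *Let $I:=\int_\Lambda^{2\Lambda}\rho^{-1-\epsilon}d\rho$. For old $k$ and all $q$ we have $0\le\alpha_k,\beta_q\lesssim\Lambda^{-\epsilon}$, and*

$$
|\alpha_k-\alpha_*I|\lesssim\Lambda^{-\epsilon}\,\frac{m+|k|}\Lambda,\qquad
|\beta_q-\beta_*IP_q|\lesssim\Lambda^{-\epsilon}\,\frac{m+|q|}\Lambda.\tag{16}
$$

*Proof.* The upper bounds follow from (7) and (9). They imply (16) when $|k|>\Lambda/2$, respectively $|q|>\Lambda/2$.

Let $|k|\le\Lambda/2$, and write $\hat k=k/|k|$. The summand of $\alpha_k$ equals

$$
|l|^{-\sigma-2}\Big(|P_l\hat k|^2+O\Big(\frac{m+|k|}\Lambda\Big)\Big).
$$

Replacing the sum of the main term by an integral costs $O(\Lambda^{-\epsilon}/(L\Lambda))$, which is acceptable because $|k|\ge2\pi/L$. The angular average of $|P_l\hat k|^2$ is $(d-1)/d$, so the integral is $\alpha_*I$.

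Let now $|q|\le\Lambda/2$. Taylor expansion gives

$$
b(k,q-k)=\frac\sigma2(\hat k\cdot\hat q)P_q\hat k+O\Big(\frac{m+|q|}\Lambda\Big),\qquad
\gamma_k+\gamma_{q-k}=2|k|^{\sigma+2}\Big(1+O\Big(\frac{m+|q|}\Lambda\Big)\Big).
$$

The condition that $q-k$ be new excludes $O(V\Lambda^{d-1}|q|)$ of the new vectors $k$. We pass to the integral as before. The angular average of $(\hat k\cdot\hat q)^2P_q\hat k\otimes P_q\hat k$ is $P_q/(d(d+2))$, so the integral is $\beta_*IP_q$. $\square$

The next lemma controls the terms that the heuristics neglect.

**Lemma 5.2.** *Let $h$ be a transverse family and $j$ a scalar family supported on old indices, both $\Lambda$-admissible. Then*

$$
\|D^\circ Rh\|^2\lesssim\Lambda^{-\epsilon}[h]^2,\qquad\|X^{2\Lambda}Rh\|^2\lesssim\Lambda^{-2\epsilon}\|h\|^2,\tag{17}
$$

$$
\|M^*h\|^2\lesssim\Lambda^d[h]^2,\qquad\|(X^{2\Lambda})^*Tj\|^2\lesssim\Lambda^{d-\epsilon}\|j\|^2,\tag{18}
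$$

$$
|\langle MRh,Tj\rangle|\lesssim\Lambda^{-3\epsilon/2}\big(\|h\|\,[j]+[h]\,\|j\|\big).\tag{19}
$$

*Proof.* On polynomials with at least one new particle we have $\mathcal N'\ge\Lambda^{d+\epsilon}$. Moreover, $R$ and $T$ commute with $\mathcal P^\circ$. Hence (15) and Lemma 5.1 give

$$
\begin{aligned}
\|Rh\|^2&\lesssim\Lambda^{-d-2\epsilon}\|h\|^2,&\quad\|(\mathcal P^\circ)^{1/2}Rh\|^2&\lesssim\Lambda^{1-d-2\epsilon}[h]^2,\\
\|Tj\|^2&\lesssim\Lambda^{-\epsilon}\|j\|^2,&\|(\mathcal P^\circ)^{1/2}Tj\|^2&\lesssim\Lambda^{1-\epsilon}[j]^2 .
\end{aligned}\tag{20}
$$

The first bound in (17) follows because $\gamma_k\lesssim\Lambda^{d+\epsilon-1}|k|$ for old $k$. The second bounds in (17) and (18) follow from Lemma 4.1.

It remains to treat $M$. Let $G$ be a polynomial on which $\mathcal P\lesssim\Lambda$, and let $w$ be any transverse family. We have

$$
\langle M_SG,w\rangle=V^{-1/2}\sum_{k\text{ new},\ l\text{ old}}\big\langle a_kG,\,s(k,l)\cdot a_{-l}w_{k+l}\big\rangle .
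$$

Cauchy–Schwarz with weight $|l|$, together with the first bound in (8), yields

$$
|\langle M_SG,w\rangle|^2\lesssim\Lambda^{d-1}\|G\|^2\,\|(\mathcal P^\circ)^{1/2}w\|^2.\tag{21}
$$

For $M_B$ we claim that

$$
V^{-1}\sum_{\substack{k+l=q\\k\text{ new},\ l\text{ old}}}\frac{|b(k,l)|^2}{|k||l|}\lesssim\Lambda^{d-3}|q| .
$$

If $|q|\ge\Lambda/2$, this is contained in (8). Otherwise $\Lambda<|k|\le\Lambda+|q|$ and $|l|\ge\Lambda/2$, so the sum has $O(V\Lambda^{d-1}|q|)$ terms, each of which is $O(\Lambda^{-2})$ by (9). By Cauchy–Schwarz, the claim gives

$$
\sum_q|q|^{-1}\|(M_BG)_q\|^2\lesssim\Lambda^{d-3}\sum_{k\text{ new},\ l\text{ old}}|k||l|\,\|a_ka_lG\|^2\lesssim\Lambda^{d-2}\|(\mathcal P^\circ)^{1/2}G\|^2,
$$

and therefore

$$
|\langle M_BG,w\rangle|^2\lesssim\Lambda^{d-2}\|(\mathcal P^\circ)^{1/2}G\|^2\sum_q|q|\,\|w_q\|^2.\tag{22}
$$

The choice $w=h$, $G=M^*h$ in (21) and (22) gives the first bound in (18). The choice $w=Tj$, $G=Rh$, combined with (20), gives (19). $\square$

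## 6. Construction of test functions and flows

We keep the notation of Section 5. We write $(\lambda,\eta)$ for $(\tilde\lambda,\tilde\eta)(\Lambda)$ and $(\lambda_+,\eta_+)$ for $(\tilde\lambda,\tilde\eta)(2\Lambda)$, and we set

$$
g:=\frac1{\lambda_+\eta_+},\qquad f:=g\Lambda^{-\epsilon}\le1 .
$$

By (4) we have $\lambda\eta=\lambda_+\eta_+\big(1+g(\alpha_*+\beta_*)I\big)$, and hence

$$
\frac\lambda{\lambda_+}=1+g\alpha_*I+O(f^2),\qquad\frac\eta{\eta_+}=1+g\beta_*I+O(f^2).\tag{23}
$$

Besides the energy $E$ of a test pair or flow, we track the quantity $W$ obtained from (10) or (11) by replacing $\|\cdot\|$ with $[\,\cdot\,]$. Admissibility gives $W\lesssim E$. The same quantities at level $2\Lambda$, with $[\,\cdot\,]$ now normalized by $2\Lambda$, are denoted by $E_+$ and $W_+$. In both cases we shall prove

$$
E_+\le E+O(fW+f^2E),\qquad W_+\le\tfrac34W+O(fE).\tag{24}
$$

The second inequality drives $W/E$ down to $O(f)$. This compensates for the lack of scale separation, and it makes the relative loss per shell quadratic in $f$.

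**Lemma 6.1.** *Let $(F,y)$ be a test pair at level $\Lambda$, and let $Y=y+X^\Lambda F$. Put*

$$
F_+:=F-gRY .
$$

*Then $(F_+,y)$ is a test pair at level $2\Lambda$, and (24) holds.*

*Proof.* We have $\mathcal P\le9\Lambda$ on the components of $Y$, so $\mathcal P\le13\Lambda$ on $F_+$. This gives the first claim.

The polynomial $RY$ has exactly two new particles and $F$ has none. Therefore (15) and (17) yield

$$
\|DF_+\|^2=\|DF\|^2+g^2\langle Y,\beta Y\rangle+O\big(gf[Y]^2\big).
$$

By (14),

$$
Y_+:=y+X^{2\Lambda}F_+=Y+TDF-gX^{2\Lambda}RY .
$$

We decompose $Y_+$ orthogonally according to the number of new particles. The part with none is $(1-g\beta)Y$, and the part with one is $TDF-gMRY$. By (17), both $gMRY$ and the remaining part have norm $O(f\|Y\|)$. Thus

$$
\|Y_+\|^2=\|Y\|^2-2g\langle Y,\beta Y\rangle+\langle DF,\alpha DF\rangle-2g\operatorname{Re}\langle MRY,TDF\rangle+O\big(f^2\|Y\|^2\big).
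$$

By (19), the mixed term satisfies

$$
\eta_+^{-1}g\,|\langle MRY,TDF\rangle|\lesssim f^{3/2}(EW)^{1/2}\le fW+f^2E .
$$

Since $\lambda_+g=\eta_+^{-1}$, we arrive at

$$
E_+=\lambda_+\langle DF,(1+g\alpha)DF\rangle+\eta_+^{-1}\langle Y,(1-g\beta)Y\rangle+O(fW+f^2E).
$$

By (16), replacing $\alpha$ and $\beta$ with $\alpha_*I$ and $\beta_*I$ costs $O(fW)$. The first inequality in (24) then follows from (23).

The same estimates show that

$$
\lambda_+\|DF_+-DF\|^2+\eta_+^{-1}\|Y_+-Y\|^2\lesssim fE .
$$

These increments are $2\Lambda$-admissible, so the bound persists with $[\,\cdot\,]$ in place of $\|\cdot\|$. For a fixed family, $[\,\cdot\,]^2$ is halved when $\Lambda$ is doubled. The triangle inequality thus gives

$$
W_+^{1/2}\le\big(\tfrac12(1+O(f))W\big)^{1/2}+O\big((fE)^{1/2}\big).
$$

Squaring and using $W\lesssim E$, we obtain the second inequality in (24). $\square$

For flows, the divergence has to be preserved exactly. We first add the Stokes flow driven by $j$. Every unwanted term in the divergence then contains a new particle, and so it can be removed by a current in the new modes.

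**Lemma 6.2.** *For every flow $(j,v)$ at level $\Lambda$ there is a flow $(j_+,v_+)$ at level $2\Lambda$ with the same divergence, such that $\mathbb Ev_+=\mathbb Ev$ and (24) holds.*

*Proof.* Let $j^\flat$ be the restriction of $j$ to $|k|\le\Lambda/2$, and put

$$
v_+:=v+gTj^\flat .
$$

The family $Tj^\flat$ has exactly one new particle, so it is centered and orthogonal to $v$. By (14) and (15), the part of $(X^{2\Lambda})^*Tj^\flat$ without new particles is $D^*\alpha j^\flat$. Hence every term of

$$
\Psi:=M^*v+g\big((X^{2\Lambda})^*Tj^\flat-D^*\alpha j^\flat\big)
$$

contains a new particle. Since $T^*$ and $S'^*$ annihilate $v$, we have

$$
(X^{2\Lambda})^*v_+=(X^\Lambda)^*v+gD^*\alpha j^\flat+B'^*v+\Psi .
$$

We define

$$
j_+:=j-g\alpha j^\flat-D'\big(Rv+\mathcal N'^{-1}\Psi\big).
$$

Because $D^*D'=\mathcal N'$ and $\mathcal N'R=B'^*$, it follows that

$$
D^*j_++(X^{2\Lambda})^*v_+=D^*j+(X^\Lambda)^*v .
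$$

Next we check the support conditions. The family $Tj^\flat$ is supported in $\Lambda/2\le|q|\le5\Lambda/2$, and $\mathcal P\le14\Lambda\le28|q|$ on its components. On $Rv$ and $\Psi$ we have $\mathcal P\le18\Lambda$. Thus $(j_+,v_+)$ is a flow at level $2\Lambda$.

We turn to the energy. By (15),

$$
\begin{aligned}
\|v_+\|^2&=\|v\|^2+g^2\langle j,\alpha j^\flat\rangle,\\
\|j_+\|^2&=\|j-g\alpha j^\flat\|^2+\langle v,\beta v\rangle+2\operatorname{Re}\langle Rv,\Psi\rangle+\langle\Psi,\mathcal N'^{-1}\Psi\rangle .
\end{aligned}
$$

By (18), the last term satisfies

$$
\langle\Psi,\mathcal N'^{-1}\Psi\rangle\le\Lambda^{-d-\epsilon}\|\Psi\|^2\lesssim\Lambda^{-\epsilon}[v]^2+f^2\|j\|^2 .
$$

Counting new particles shows that $\langle Rv,\Psi\rangle=g\langle MRv,Tj^\flat\rangle$. Hence (19) gives $\lambda_+^{-1}|\langle Rv,\Psi\rangle|\lesssim f^{3/2}(EW)^{1/2}$. Since $\eta_+g=\lambda_+^{-1}$, we obtain

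$$
E_+=\lambda_+^{-1}\big(\|j\|^2-g\langle j,\alpha j^\flat\rangle\big)+\eta_+\langle v,(1+g\beta)v\rangle+O(fW+f^2E).
$$

Replacing $j^\flat$ with $j$ costs $O(fW)$, because $\|j-j^\flat\|^2\le2[j]^2$. The first inequality in (24) now follows from (16) and (23).

The bounds above also give $\lambda_+^{-1}\|j_+-j\|^2+\eta_+\|v_+-v\|^2\lesssim fE$. The second inequality in (24) follows from this as in Lemma 6.1. $\square$

**Lemma 6.3.** *Let $\Lambda=2^{-n}\ge m$ with $n\in\mathbb N_0$. Starting from a test pair or a flow at level $\Lambda$ with energy $E_0$, apply Lemma 6.1 or Lemma 6.2 $n$ times. The resulting competitor at level $1$ has energy at most*

$$
\big(1+O(\epsilon+r^{-1})\big)\,\Lambda^{-C_0\epsilon^2}E_0,
$$

*where $C_0$ depends only on $d$.*

*Proof.* Let $E_i,W_i,f_i$ be the quantities at level $2^i\Lambda$, and let $\bar E_i:=\max_{p\le i}E_p$. Since $W_0\lesssim E_0$, the second inequality in (24) gives

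$$
W_i\lesssim\bar E_i\Big(\big(\tfrac34\big)^i+\sum_{p<i}\big(\tfrac34\big)^{i-p}f_p\Big).
$$

We insert this into the first inequality and multiply over $i<n$. With $2f_if_p\le f_i^2+f_p^2$ we get

$$
\bar E_n\le E_0\exp\Big(O\Big(\max_if_i+\sum_if_i^2\Big)\Big).
$$

By (5) we have $f_i\lesssim\epsilon+(r+n-i)^{-1}$. The exponent is therefore $O(\epsilon+r^{-1}+\epsilon^2n)$. $\square$

## 7. Proof of Theorem 1.2

Choose $\Lambda\in\{1,\frac12,\frac14,\dots\}$ with $\Lambda/2<\max\{|k|,m\}\le\Lambda$. Then $\gamma_k\gtrsim\Lambda^\sigma|k|^2$. In this section $\Theta$ stands for a factor of the form

$$
\kappa\,\big(1+O(\epsilon+r^{-1})\big)\big(1+O(\delta+\delta^2)\big)\,\Lambda^{-C_0\epsilon^2}.
$$

We start with the mobility. Let $U=(-\mathcal G)^{-1}Z_k$. By (2) and Lemma A.1,

$$
\|U\|_1^2=\langle Z_k,U\rangle=\frac1{\lambda(k)\gamma_k}.
$$

Consider the test pair $(Z_k,0)$ at level $\Lambda$. Lemma 4.1 gives $\|X^\Lambda Z_k\|^2\lesssim\Lambda^{d-2}|k|^2\lesssim\Lambda^{-\epsilon}\gamma_k$. By (5), the energy of this pair is thus $(1+O(\epsilon+r^{-1}))\tilde\lambda(\Lambda)\gamma_k$. Lemma 6.3 turns it into a test pair $(F,0)$ at level $1$. Each correction has at least two particles, so $\langle F,Z_k\rangle=1$. Hence (12) reads $1\le\Theta\tilde\lambda(\Lambda)\gamma_k\|U\|_1^2$, that is,

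$$
\lambda(k)\le\Theta\,\tilde\lambda(\Lambda).
$$

For the opposite bound, take the flow at level $\Lambda$ whose only non-zero component is $j_k=\gamma_k^{-1/2}$. It has divergence $Z_k$ and energy $1/(\tilde\lambda(\Lambda)\gamma_k)$. We extend it to level $1$ by Lemma 6.3. Since $\langle Jv,Z_k\rangle=0$, estimate (13) gives $\|U\|_1^2\le\Theta/(\tilde\lambda(\Lambda)\gamma_k)$, that is,

$$
\lambda(k)\ge\Theta^{-1}\tilde\lambda(\Lambda).
$$

We now turn to the viscosity. Let $y$ be the family whose only non-zero component is $y_k=e$. Then $Ky=-\iota|k|\,e\cdot u_k$, and $U=(-\mathcal G)^{-1}Ky$ satisfies

$$
\|U\|_1^2=\langle Ky,U\rangle=\frac1{\eta(k)}.
$$

The test pair $(0,y)$ at level $\Lambda$ has energy $1/\tilde\eta(\Lambda)$. We extend it to a pair $(F,y)$ at level $1$. Since $\langle F,Ky\rangle=0$, estimate (12) gives

$$
\eta(k)\ge\Theta^{-1}\tilde\eta(\Lambda).
$$

For the upper bound, take $v=y$ and $j=-D\mathcal N^{-1}(X^\Lambda)^*y$. This is a flow at level $\Lambda$ with divergence zero. As $(X^\Lambda)^*y=(B^\Lambda)^*y$, we have

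$$
\|j\|^2\le2V^{-1}\sum_{\substack{l+p=k\\|l|,|p|\le\Lambda}}\frac{|b(l,p)|^2}{\gamma_l+\gamma_p}.
$$

The longer of $l$ and $p$ has length at least $|k|/2$, so $\gamma_l+\gamma_p\gtrsim\Lambda^\sigma|l||p|$. Thus (8) gives $\|j\|^2\lesssim\Lambda^{-\epsilon}$, and by (5) the energy is $(1+O(\epsilon+r^{-1}))\tilde\eta(\Lambda)$. After extension to level $1$ we still have $\mathbb Ev=y$, so that $\langle Jv,Ky\rangle=\langle v,y\rangle=1$. Now (13) gives

$$
\eta(k)\le\Theta\,\tilde\eta(\Lambda).
$$

It remains to compare with the statement. By (3) and (5), replacing $\Lambda$ with $\max\{|k|,m\}$ changes $\tilde\lambda$ and $\tilde\eta$ by a factor $1+O(\epsilon+r^{-1})$. By (4), they agree with $\lambda_0\tau^\theta$ and $\eta_0\tau^{1-\theta}$ up to a factor between $\kappa^{-1}$ and $\kappa$. If $\delta$ is small, then $\kappa=1$ and $r^{-1}\le\delta$, which gives the last assertion of the theorem. $\square$

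## 8. Proof of Theorem 1.1

Let $m=0$. Constants may now also depend on $\lambda_0$ and $\eta_0$. We put $z:=d+\epsilon\ge3$ and $k_0:=2\pi/L$, and we prove for all $d\ge3$ and $0\le\epsilon\le\epsilon_0$ that

$$
L^{z-C_0\epsilon^2}\tau(k_0)^{-\theta}\lesssim t_{\rm rel}\lesssim t_L:=L^{z+C_0\epsilon^2}\tau(k_0)^{-\theta}.\tag{25}
$$

Theorem 1.1 is the case $d=4$, $\epsilon=0$. Since $\epsilon\le\frac14$, we have $\tau(k_0)\lesssim L^{1/3}$, and hence

$$
t_L\gtrsim L^{z-1/3}\ge L^{8/3}.\tag{26}
$$

On centered functions, the semigroup property gives $\int_0^\infty\|e^{t\mathcal G}\|\,dt\le2t_{\rm rel}$. Thus $1/(\lambda(k)\gamma_k)\le2t_{\rm rel}$, and the lower bound in (25) follows from Theorem 1.2 with $|k|=k_0$.

The upper bound concerns all observables, so we need flows with a general divergence.

**Lemma 8.1.** *Every centered polynomial $G$ in $\varphi$ with $\mathcal P\le1$ on $G$ is the divergence of a flow at level $1$ with energy $E\lesssim t_L\|G\|^2$.*

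*Proof.* Write $G=\sum_\Lambda G_\Lambda$, where $\Lambda\in[k_0,1]$ is dyadic and $\Lambda/2<\mathcal P\le\Lambda$ on $G_\Lambda$. Then $(D\mathcal N^{-1}G_\Lambda,0)$ is a flow at level $\Lambda$ with divergence $G_\Lambda$. Since $\mathcal N\ge k_0^{z-1}\mathcal P$, its energy is at most a constant times

$$
L^z(L\Lambda)^{-1}\tilde\lambda(\Lambda)^{-1}\|G\|^2 .
$$

By (3) and the choice of constants after (5), we have $\tilde\lambda(k_0)\le(\Lambda/k_0)^{1/2}\tilde\lambda(\Lambda)$. Lemma 6.3 therefore yields a flow at level $1$ with divergence $G_\Lambda$ and energy $O\big((L\Lambda)^{-1/2}t_L\|G\|^2\big)$. The flows at level $1$ form a linear space with norm $E^{1/2}$, and $\sum_\Lambda(L\Lambda)^{-1/4}\lesssim1$. Summing over $\Lambda$ completes the proof. $\square$

We use the following form of the Gearhart–Prüss theorem [W21, Theorem 1.3]. If $\mathcal G$ generates a contraction semigroup on a Hilbert space, and if $\|(\mathcal G+\iota\omega)U\|\ge\nu\|U\|$ for all $\omega\in\mathbb R$ and all $U$ in its domain, then $\|e^{t\mathcal G}\|\le e^{\pi/2-\nu t}$. It thus suffices to show that every centered $U$ in the domain of $\mathcal G$ satisfies

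$$
\|U\|\lesssim t_L\|G\|,\qquad\text{where }G:=-(\mathcal G+\iota\omega)U.\tag{27}
$$

Put $N:=\|U\|\,\|G\|$. Lemma A.1 gives $\|U\|_1^2\le N$. Let $U_0$ be the orthogonal projection of $U$ onto the finite-dimensional space of polynomials in $\varphi$ on which $\mathcal P\le L^{-2/3}$. This projection commutes with $\mathcal S$. On its kernel we have

$$
\mathcal S\gtrsim\min\{L^{-2},L^{1-z}L^{-2/3}\}=L^{1/3-z}.
$$

In view of (26), this gives

$$
\|U-U_0\|^2\lesssim t_LN.\tag{28}
$$

Suppose first that $|\omega|\ge L^{-2}$. Testing the definition of $G$ with $U_0$ gives

$$
\langle U_0,G\rangle=\langle\mathcal SU_0+KXU_0,U\rangle-\iota\omega\|U_0\|^2 .
$$

By Lemma 4.1 we have $\|KXU_0\|_{-1}\lesssim\|XU_0\|\lesssim L^{-2/3}\|U_0\|$. It follows that

$$
L^{-2}\|U_0\|^2\lesssim N+L^{-2/3}\|U_0\|N^{1/2},
$$

and so $\|U_0\|^2\lesssim L^{8/3}N\lesssim t_LN$.

Suppose next that $|\omega|\le L^{-2}$. Let $(j,v)$ be the flow of Lemma 8.1 with divergence $U_0$. Since $|q|\ge k_0$, we have $\|Jv\|\lesssim L\|v\|$ and $\|Jv\|_{-1}\lesssim L^2\|v\|$. Hence

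$$
|\langle Jv,\mathcal GU\rangle|\lesssim\|v\|\big(L\|G\|+\|U\|_1\big).
$$

Together with (13), this gives

$$
\|U_0\|^2=\langle U_0,U\rangle\lesssim t_L^{1/2}\|U_0\|\big(N^{1/2}+L\|G\|\big).
$$

In both cases, (28) and $L^2\lesssim t_L$ lead to $\|U\|^2\lesssim t_L\|U\|\|G\|+t_L^2\|G\|^2$. This implies (27), and thereby (25). $\square$

## Appendix A. Preliminaries on the generator

We record the standard facts about (1) that were used above. Constants in this appendix may depend on $L$.

**Lemma A.1.** *The system (1) has global solutions and preserves the measure proportional to $e^{-H}$. It defines a strongly continuous contraction semigroup on the corresponding $L^2$ space. For $U$ in the domain of $\mathcal G$ and every polynomial $G$ in $(\varphi,u)$,*

$$
\langle G,-\mathcal GU\rangle=\langle(\mathcal S+\mathcal A)G,U\rangle,\qquad\operatorname{Re}\langle U,-\mathcal GU\rangle=\|U\|_1^2 .
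$$

*Proof.* The system is a finite-dimensional SDE with polynomial drift and non-degenerate additive noise. Its quadratic terms conserve $H$. They also form a divergence-free vector field on phase space: since there is no zero mode, the quadratic term in the equation for a given mode does not involve that mode. As $-\mathcal SH$ is bounded above, the diffusions generated by $-\mathcal S+\mathcal A$ and $-\mathcal S-\mathcal A$ do not explode.

When killed on leaving $\{H<n\}$, these two diffusions are in duality with respect to $e^{-H}$. The duality persists as $n\to\infty$. This gives the invariance of the measure, and hence the statement on the semigroup. It also shows that $\mathcal GU=(-\mathcal S+\mathcal A)U$ in the sense of distributions. By elliptic regularity, $U$ has locally square-integrable second derivatives.

Let $\zeta_n=\zeta(H/n)$, where $\zeta$ is smooth, compactly supported and equal to $1$ near the origin. Then $\mathcal A\zeta_n=0$ and $|\nabla\zeta_n|^2=O(1/n)$, while $\mathcal S\zeta_n$ is uniformly bounded and tends to zero pointwise. Testing the equation with $\zeta_nG$ and with $\zeta_n^2U$, and letting $n\to\infty$, gives the two identities. $\square$

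For fixed $L$ the operator $\mathcal S$ has a spectral gap. The second identity therefore shows that $e^{t\mathcal G}$ decays exponentially on centered functions. In particular, the integrals in (2) converge, and $(-\mathcal G)^{-1}=\int_0^\infty e^{t\mathcal G}dt$ is well defined on centered functions.
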